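\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\La{\Lambda}
\def\cE{{\cal E}}
\def\cI{{\cal I}}
\def\cJ{{\cal J}}
\def\cK{{\cal K}}
\def\cM{{\cal M}}
\def\cN{{\cal N}}
\def\cO{{\cal O}}
\def\cW{{\cal W}}
\def\cY{{\cal Y}}
\def\fX{\mathfrak{X}}
\def\fU{\mathfrak{U}}
\def\rk{\operatorname{rk}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Aut{\operatorname{Aut}}
\def\Gal{\operatorname{Gal}}
\def\Ind{\operatorname{Ind}}
\def\Sym{\operatorname{Sym}}
\def\Fil{\operatorname{Fil}}
\def\Sel{\operatorname{Sel}}
\def\coker{\operatorname{coker}}
\def\ad{\operatorname{ad}}
\title{Selmer groups of symmetric powers over division towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
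\begin{document}
\maketitle
\begin{abstract}
We consider the Selmer groups of the symmetric powers of an ordinary non-CM elliptic curve over its field of $p$-power division points, the base field being totally real. On one eigenspace of the homothety $-1$, we prove the conjectured formula for the Iwasawa corank for all but a bounded number of Tate twists, with a bound independent of the symmetric power. For some curves we obtain the formula without exception, including Harris's cotorsion conjecture. No hypothesis on $\mu$-invariants or on $p$-adic regulators is made.
\end{abstract}

Let $E$ be an elliptic curve without complex multiplication over a totally real field $F$ of degree $d$. Fix an odd prime $p$ such that $E$ has good ordinary or multiplicative reduction at every place above $p$, and put
$$T=T_pE,\qquad V=T\otimes\Q_p,\qquad S^n=\Sym^nV,\qquad A_n=S^n/\Sym^nT.$$
The Galois group $G$ of
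$$F_\infty=F(E[p^\infty])$$
over $F$ is open in $\Aut(T)$ \cite{serre}. Let $\La=\Z_p[[G]]$. A finitely generated $\La$-module $M$ has a rank $\rk M$, namely its rank over the Iwasawa algebra of any open torsion-free pro-$p$ subgroup, divided by the index of that subgroup. We call $M$ {\em torsion} if $\rk M=0$.

Each place $w|p$ of $F_\infty$ determines a line $L_w\subset V$, stable under the decomposition group, with $V/L_w$ unramified. This gives a filtration
$$\Fil_w^kS^n=L_w^k\,S^{n-k},$$
understood to be zero for $k>n$, and an image filtration on $A_n$. Let $\Sigma$ be a finite set of places of $F$ containing those above $p\infty$ and those of bad reduction, and let $F_\Sigma$ be the maximal extension of $F$ unramified outside $\Sigma$. For $0\le k\le n+1$, define
$$\Sel_{n,k}=\ker\Big[H^1(F_\Sigma/F_\infty,A_n)\longrightarrow\prod_{w|p}H^1(F_{\infty,w},A_n/\Fil^k_w)\Big],$$
and let $X_{n,k}$ be its Pontryagin dual. Up to a twist and a cotorsion error, $\Sel_{n,k}$ is Greenberg's Selmer group for $S^n(1-k)$. The conjectures of Greenberg \cite{greenberg} and Bloch--Kato \cite{BK} lead one to expect the {\em rank formula}
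$$\rk X_{n,k}=d\Big(\frac{n+1}{2}-k\Big)_+,\eqno{(R_{n,k})}$$
where $x_+=\max(x,0)$. The case $n=k=1$ is the conjecture of Harris \cite{harris} that the classical Selmer group of $E$ over $F_\infty$ is cotorsion.

The formula is known for $k=0$ and $k=n+1$, where the lines $L_w$ play no role \cite{OV}. For the other $k$, it asserts that two submodules of the local cohomology are in general position. The established approach is to ascend from a cyclotomic tower. Coates and Howson \cite{CH} prove $(R_{1,1})$ in this way when $G$ is pro-$p$ and the cyclotomic Selmer group is cotorsion with $\mu$-invariant zero; see \cite{LY} for recent work on such $\mu$-invariants. The condition on $\mu$ is essential to this method, because torsion cannot be detected on coinvariants for a group like $G$ \cite{BH}. As far as we know, no case with $0<k\le n$ has been proved unconditionally for a general curve.

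Let $Z\subset G$ be the group of homotheties of finite order. Choose an open torsion-free pro-$p$ subgroup $G^\circ\subset G$ and put
$$N=\tfrac12\,d\,[G:ZG^\circ].$$
This is an integer, since the fixed field of $ZG^\circ$ is totally imaginary. For $p\ge5$ we may take a Sylow subgroup, so that $N\le d(p^2-1)/2$; for $p=3$ we can arrange $N\le12d$. If $-1\in G$, let $X'_{n,k}$ be the summand of $X_{n,k}$ on which $-1$ acts by $(-1)^n$, and put $\epsilon=1/2$. If $-1\notin G$, put $X'_{n,k}=X_{n,k}$ and $\epsilon=1$.

\begin{thm}
We have
$$\rk X'_{n,k}=\epsilon d\Big(\frac{n+1}{2}-k\Big)_+\qquad\mbox{whenever }\ |2k-n-1|\ge(N-1)^2.$$
For all $n$ and $k$, the left side exceeds the right by an amount between $0$ and $\epsilon d(N-1)/2$. If $F=\Q$ and $E$ has a rational $p$-isogeny, both statements hold for the whole of $X_{n,k}$, with $1$ in place of $\epsilon$.
\end{thm}

For even $n$, the summand $X'_{n,k}$ is the one that governs the fields $K_m$ generated over $F$ by the $x$-coordinates of the points of order $p^m$. So the theorem gives the dimension predicted by Bloch and Kato over these fields, up to a smaller order of magnitude.

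\begin{cor}
Let $n$ be even, $-n\le r\le1$, and $|n+2r-1|\ge(N-1)^2$. Then, as $m\to\infty$,
$$\dim H^1_f(K_m,S^n(r))=\Big(r+\frac{n-1}{2}\Big)_+[K_m:\Q]+O\big([K_m:\Q]^{3/4}\big).$$
\end{cor}

When $N$ is small there are few exceptions, or none.

\begin{cor}
Let $F=\Q$.

(i) If $p=3$ and $E$ has a rational cyclic isogeny of degree $9$, then $(R_{n,k})$ holds for all $n$ and $k$. In particular, Harris's conjecture holds for $E$ at $3$.

(ii) If $p=5$ and $E$ has a rational $5$-isogeny, then $(R_{n,k})$ holds whenever $2k\ne n+1$.
\end{cor}

Part (ii) applies, for example, to the curves of conductor $11$, and settles the formula for all their even symmetric powers at $5$.

The proof has two parts. The first reads the local condition as a zero of prescribed order of a binary form whose coefficients lie in an Iwasawa module. An argument of Wronskian type, modelled on Shidlovsky's lemma \cite{shid}, then reduces the theorem to a semistability property of one classical module. The second part deduces this property from the vanishing of adjoint Selmer groups proved by Newton and Thorne \cite{NT,thorne}. Their theorem says nothing about non-abelian layers of the tower. We apply it over $F$ itself, to symmetric powers of growing degree, on which torsion Iwasawa modules contribute little. Bounds of this last kind, obtained from the zeros of an annihilator, are due to Coates and Kim \cite{CK} for commutative groups, and to Fu \cite{fu} and Zehavi \cite{zehavi} for semisimple ones.

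We do not prove the rank formula in full. The theorem leaves open a strip of bounded width around $2k=n+1$, which contains the general case of Harris's conjecture. In general it also leaves open the other eigenspace of $-1$, because odd symmetric powers do not occur in the adjoint representations that we use.

\section{Preliminaries on Iwasawa modules}

Modules are finitely generated left modules, and we write $G(m)$ for the kernel of $G\to\Aut(T/p^m)$. For a closed subgroup $H\subset G$, the ring $\La(H)=\Z_p[[H]]$ is Noetherian and semiprime, and $\La$ is flat over it. Its ring of fractions $Q(H)$ is semisimple, and is a skew field if $H$ is torsion-free and pro-$p$; see \cite{ABsurvey}. Put $Q=Q(G)$. The rank of a $Q$-module lies in $[G:G^\circ]^{-1}\Z$ and vanishes only for the zero module. A {\em lattice} in a $Q(H)$-module is a $\La(H)$-submodule that spans it. For a character $\zeta$ of $Z$, a subscript $\zeta$ denotes the eigenspace. The idempotent of a character $\theta$ of a finite group is written $e_\theta$.

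Let $W$ be a finite-dimensional continuous $\Q_p$-representation of $H$. With the diagonal action, $\La(H)\otimes W$ is free over $\La(H)[1/p]$. Hence the homomorphism $\La(H)\to\La(H)\otimes\End W$ takes regular elements to regular elements, and $M\mapsto M\otimes_{\Q_p}W$ is an exact functor on $Q(H)$-modules that multiplies ranks by $\dim W$. The functor $\Ind_H^GM=Q\otimes_{Q(H)}M$ is also exact, and
$$(\Ind_H^GM)\otimes W=\Ind_H^G(M\otimes W)$$
when $W$ is a representation of $G$.

We need two ways of detecting the rank. The first is Harris's estimate (\cite{harris}, theorem 1.10 and its correction; see also \cite{BLLS}):
\begin{equation}\label{growth}
\dim\,(M_{G(m)}\otimes\Q_p)=\rk M\cdot[G:G(m)]+O(p^{3m}).
\end{equation}
For the second, let $H\subset G$ be open and uniform. The localization of $\La(H)$ at $(p)$ is a non-commutative discrete valuation ring. If $M$ is killed by a power of $p$, let $\mu(M)$ be the length of its localization, divided by $[G:H]$. This number does not change when $H$ shrinks, and does not increase on passing to a quotient of $M$. For any $\La$-module $M$,
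\begin{equation}\label{mu}
\mu(M/p^aM)\ge a\rk M,\qquad\mbox{and $\mu(M/p^aM)$ is bounded in $a$ if $M$ is torsion.}
\end{equation}

Let $B\subset G$ be the stabilizer of a line $L\subset V$. Since $p$ is odd, $B=B^\circ\rtimes\Delta$, where $B^\circ$ is torsion-free and pro-$p$, and $\Delta\supset Z$ is abelian of exponent dividing $p-1$. The character of $\Delta$ on $L\otimes(V/L)^{-1}$ has kernel $Z$.

\begin{lem}\label{borel}
Every $Q(B)$-module $M$ is a direct sum of modules $Q(B)e_\theta$, for characters $\theta$ of $\Delta$, and $\Ind_B^GQ(B)e_\theta$ has rank $1/|\Delta|$. Every lattice in $M$ is contained in one isomorphic to a direct sum of modules $\La(B)e_\theta$.
\end{lem}
{\em Proof.} The module $Q(B)e_\theta$ has dimension one over $Q(B^\circ)$, so it is simple, and $Q(B)$ is the sum of these modules. The induced module has the lattice $\La e_\theta$, which is free over $\La(G(1))$ of rank $[G:G(1)]/|\Delta|$.

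For the last statement we may assume that $M=Q(B)e_\theta$. Given generators $x_i$ of the lattice, choose a regular $a\in\La(B)$ with all $x_ia\in\La(B)$. Since $\La(B)$ is semiprime, $c=e_\theta abe_\theta$ is non-zero for some $b\in\La(B)$. Right multiplication by $c$ is an automorphism of the simple module $M$ that carries the lattice into $\La(B)e_\theta$. $\Box$
\medskip

The next lemma is an averaged form of the bounds in \cite{fu} and \cite{zehavi}, and the proof is a simple case of their method. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\kappa$. We extend scalars to $\cO$ without comment, and measure dimensions over its fraction field.

\begin{lem}\label{kernel}
Let $H\subset SL_2(\Z_p)$ be the principal congruence subgroup of level $p^c$, with $c\ge2$, and let $0\ne f\in\cO[[H]]$. Then
$$\sum_{n\le b}(n+1)\dim\ker(f|S^n)=O(b^2).$$
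\end{lem}
{\em Proof.} Let $x_1,x_2,x_3$ be $p$ times the standard basis of $\mathfrak{sl}_2(\Z_p)$, with $x_2$ diagonal, and let $\cal U$ be the enveloping algebra of their $\cO$-span. Then ${\cal U}/\varpi$ is the commutative polynomial ring $\kappa[x_1,x_2,x_3]$. Expand $f$ as an ordered power series in the $\exp(p^{c-1}x_i)-1$. This series converges in the $p$-adic completion of $\cal U$, to an element that acts as $f$ does on every $S^n$. The element is non-zero, because polynomial functions are dense in the continuous functions on $H$. Dividing by a power of $\varpi$, we get an element $f_1$ whose reduction $\bar f_1$ is a non-zero polynomial.

The image ${\cal U}_b$ of $\cal U$ in $\prod_{n\le b}\End S^n$ is an $\cO$-lattice, by the density theorem. In it, $x_1^{b+1}=x_3^{b+1}=0$, and $x_2$ satisfies a monic integral equation of degree $2b+1$. So ${\cal U}_b$ is spanned by monomials of degree at most $4b$. The sum in the statement is the rank of ${\cal U}_b/f_1{\cal U}_b$. It is therefore at most the dimension of the span of these monomials in $\kappa[x_1,x_2,x_3]/(\bar f_1)$, which is $O(b^2)$. $\Box$
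\medskip

Put $W_m=S^{2m}\otimes(\det V)^{-m}$.

\begin{lem}\label{approx}
Let $\chi_0:G\to\mu_{p-1}$ be a character, and let $\zeta=\chi_0|Z$. Take finitely many $\La$-modules on which $Z$ acts by $\zeta$. Then there are a character $\psi$ of $G$ of $p$-power order and an infinite set of $m$, of any prescribed parity, along which each of these modules $M$ satisfies
$$\dim\Hom_G(M,W_m\otimes\chi_0\psi)=2m|Z|\rk M+O(1).$$
\end{lem}
{\em Proof.} A finite normal subgroup of $G$ centralizes an open subgroup, and so lies in $Z$. Thus $G/Z$ has no non-trivial finite normal subgroup, which implies that $\F_p[[G/Z]]$ is a prime ring (\cite{AB}, theorem A). Hence $\Z_p[[G/Z]]$ is prime. Twisting by $\chi_0$ identifies this ring with $\La e_\zeta$, so $Qe_\zeta$ is simple. Consequently there are integers $a>0$ and $b=a|Z|\rk M$, and maps
$$M^a\to(\La e_\zeta)^b,\qquad(\La e_\zeta)^b\to M^a$$
with torsion cokernels. Applying $\Hom_G(-,W_m\otimes\chi_0\psi)$, we see that it is enough to treat the direct sum of all these cokernels. So we may assume given one torsion module $M$.

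Choose $c\ge2$ with $G(c)=1+p^c\End T$. Then $G(c)=H\times C$, with $H$ as in lemma \ref{kernel} and $C\simeq\Z_p$ the subgroup of scalars. Take $s$ generators of $M$ and, by the Ore condition, a non-zero $f\in\La(G(c))$ that kills each of them. Then
$$\dim\Hom_G(M,W)\le s\dim\ker(f|W)$$
for every $W$. By Weierstrass preparation, $f$ specializes to zero at only finitely many characters of $C$. Choose $\psi$, of $p$-power order and factoring through the determinant, whose restriction to $C$ is not one of them. On $W_m\otimes\chi_0\psi$, the element $f$ then acts as a fixed non-zero element of $\cO[[H]]$ acts on $S^{2m}$. By lemma \ref{kernel}, its kernel has bounded dimension for infinitely many $m$ of each parity. $\Box$

\section{Preliminaries on binary forms}

Let $L_1,\ldots,L_s$ be lines of $V$ in distinct $G$-orbits, with stabilizers $B_i$. Let $\Omega$ be the union of these orbits, a compact open subset of the projective line. Fix $Q(B_i)$-modules $U_i$ and put
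$$U=\bigoplus_i\Ind_{B_i}^GU_i.$$
A submodule of $U$ is {\em induced} if it has the form $\oplus_i\Ind_{B_i}^GU_i'$ with $U_i'\subset U_i$. Writing $\Fil_i^kS^n=L_i^kS^{n-k}$, we have surjections
$$\rho_{n,k}:U\otimes S^n\longrightarrow\bigoplus_i\Ind_{B_i}^G\big(U_i\otimes S^n/\Fil_i^k\big).$$
The target has rank $k\rk U$ if $k\le n+1$. We think of an element of $U\otimes S^n$ as a binary form with coefficients in $U$, and of $\rho_{n,k}$ as taking its first $k$ Taylor coefficients.

\begin{lem}\label{jets}
Every submodule $\cE'\subset U$ is contained in an induced submodule $J$ such that, for each $k\ge1$,
$$\rk\rho_{m,k}(\cE'\otimes S^m)=k\rk J$$
for infinitely many $m$.
\end{lem}
{\em Proof.} Choose lattices $M_i\subset U_i$, and put $\cM=\oplus_i\La\otimes_{\La(B_i)}M_i\subset U$. The Pontryagin dual of the $i$-th summand is the group of continuous functions $\phi:G\to M_i^\vee$ with $\phi(gb)=b^{-1}\phi(g)$ for $b\in B_i$. Hence $\cM$ is a module over the ring $C(\Omega,\Z_p)$ of continuous functions. If $A\subset\Omega$ is open and closed, its characteristic function $1_A$ commutes with an open subgroup of $G$, so it also acts on $U$.

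The sum of the $1_A\cE'$, as $A$ runs over the orbits of $G(c)$ on $\Omega$, is a $Q$-submodule that increases with $c$. Fix $c$ so large that it has reached its final value $J$. From now on, $A$ denotes one of these orbits. The module $J\cap\cM$ is stable under $G$ and under all locally constant functions, and so is its annihilator in $\cM^\vee$. By translating and patching, one sees that this annihilator consists, in the $i$-th summand, of all the $\phi$ with values in a certain $B_i$-submodule of $M_i^\vee$. Therefore $J\cap\cM=\oplus_i\La\otimes_{\La(B_i)}M_i'$ for some $M_i'\subset M_i$, and $J$ is induced. We may now replace $U$ by $J$ and $\cM$ by $J\cap\cM$. It remains to show that $\rho_{m,k}$ is surjective on $\cE'\otimes S^m$ for infinitely many $m$.

Choose a basis $t_\omega,u_\omega$ of $T$, depending continuously on $\omega\in\Omega$, with $t_\omega$ on the line $\omega$. Substituting $t_\omega=\tau$ and $u_\omega=1$ defines a ring homomorphism
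$$j:\Sym T\longrightarrow\cJ:=C(\Omega,\Z_p[\tau]/\tau^k),$$
which we extend $\Q_p$-linearly. Put $\cM_k=\cM\otimes\Z_p[\tau]/\tau^k$, a $\cJ$-module. For each $m\ge k-1$, we can identify $\cM_k$ with a lattice in the target of $\rho_{m,k}$ in such a way that
$$\rho_{m,k}(x\otimes P)=j(P)x\qquad(x\in\cM,\ P\in S^m).$$
The resulting action of $g\in G$ on $\cM_k$ depends on $m$. It is the action on $\cM$, followed by a $k\times k$ matrix of functions on $\Omega$ that tends uniformly to the identity as $g\to1$.

The map $\rho_{k-1,k}$ is an isomorphism. So for the action of degree $k-1$, the submodule
$$\cI=\sum_A1_A\,j(\Sym^{k-1}T)\,(\cE'\cap\cM)$$
has torsion quotient. By (\ref{mu}), we can fix $a$ such that
$$\mu\big(\cM_k/(\cI+p^a\cM_k)\big)<a/[G:G^\circ].$$

Next we approximate the $1_A$ by forms. Take $q\in\Sym^2T$ irreducible modulo $p$, so that $j(q)$ is a unit of $\cJ$. The elements $j(P)j(q)^{-b}$, for $b\ge0$ and $P\in S^{2b}$, form a $\Q_p$-algebra. Their constant terms in $\tau$ separate the points of $\Omega$, and hence are dense in $C(\Omega,\Q_p)$ \cite{kap}. So the algebra contains an element $\phi_0+\nu$ with $\phi_0\equiv1_A$ modulo $p$ and $\nu$ divisible by $\tau$. As $h\to\infty$,
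$$(\phi_0+\nu)^{p^h}=\sum_{i<k}\binom{p^h}{i}\phi_0^{p^h-i}\nu^i\longrightarrow1_A.$$
Thus, for every large $b$, there are forms $P_A\in S^{2b}$ with
$$j(P_A)\equiv j(q)^b1_A\pmod{p^a\cJ}.$$

Put $m=2b+k-1$ and $\cI'=\rho_{m,k}(\cE'\otimes S^m)\cap\cM_k$. The congruence shows that $j(q)^b\cI\subset\cI'+p^a\cM_k$. Multiplication by the unit $j(q)^b$ therefore gives a surjection
$$\cM_k/(\cI+p^a\cM_k)\longrightarrow\cM_k/(\cI'+p^a\cM_k).$$
Let $G$ act in degree $k-1$ on the source and in degree $m$ on the target. Since we are working modulo $p^a$, the surjection is equivariant for a small enough open subgroup. By (\ref{mu}), we get $\rk(\cM_k/\cI')<1/[G:G^\circ]$, so this rank is zero. $\Box$
\medskip

Fix a submodule $\cE\subset U$ of rank $e$, and put $R=\Sym V$. By a {\em graded submodule} $\cK\subset\cE\otimes R$ we mean a graded $R$-submodule whose pieces $\cK_m$ are $Q$-submodules. It is {\em saturated} if $Vf\subset\cK$ implies $f\in\cK$. Write $h(m)=\rk\cK_m$.

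\begin{lem}\label{hilb}
(a) If $\cK$ is saturated, there are finitely many integers $d_i\ge0$ such that
$$h(m)=[G:G^\circ]^{-1}\sum_i(m+1-d_i)_+\qquad\mbox{for all }m.$$

(b) If $\cK\ne0$ is generated by $\cK_a$, then $h(m)-h(m-1)$ is eventually equal to a constant $r>0$, and $h(m)\ge r(m+1-a)$ for $m\ge a$.
\end{lem}
We call $r$ the {\em slope} of $\cK$.
\smallskip

{\em Proof.} Consider the Koszul complex
$$0\to\cK_{m-2}\otimes\wedge^2V\to\cK_{m-1}\otimes V\to\cK_m\to0.$$
It is exact on the left. Its homology on the right is $\cK_m/V\cK_{m-1}$, and in the middle it is a twist of
$$\{f\in\cE\otimes S^{m-2}\ |\ Vf\subset\cK\}/\cK_{m-2}.$$
The second difference $h(m)-2h(m-1)+h(m-2)$ is the rank of the former minus the rank of the latter.

In case (a), the second differences are therefore non-negative multiples of $[G:G^\circ]^{-1}$. Only finitely many are non-zero, because $h(m)\le e(m+1)$. This gives the formula.

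In case (b), they are at most zero for $m>a$. So the first differences are non-increasing from $m=a$ on. They are non-negative because $h\ge0$, and hence they reach a final value $r\ge0$. This gives the inequality. It also shows that the middle homology vanishes for large $m$, so that $\cK$ agrees in large degrees with its saturation
$$\{f\ |\ S^bf\subset\cK\mbox{ for some }b\}.$$
Applying (a) to the saturation, which is non-zero, gives $r>0$. $\Box$
\medskip

We call $\cE\subset U$ {\em semistable} if $\rk U=2e>0$ and
$$\rk(\cE\cap J)\le\tfrac12\rk J$$
for every induced submodule $J$.

\begin{prop}\label{zero}
Suppose that $\cE$ is semistable, and that $e=N/[G:G^\circ]$. For each $k\ge0$, there are integers $b_1,\ldots,b_N$ with $b_i\ge1-N$ and $\sum b_i=0$ such that
$$\rk\coker\big(\rho_{n,k}|\cE\otimes S^n\big)=\frac eN\sum_{i=1}^N(2k-n-1+b_i)_+$$
for all $n\ge0$ with $n+1\ge k$.
\end{prop}
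{\em Proof.} For $k=0$ take all $b_i=0$. Let $k\ge1$, and let $K(n,k)$ be the kernel of $\rho_{n,k}$ on $\cE\otimes S^n$. We first show that
\begin{equation}\label{shid}
K(n,k)\ne0\quad\Longrightarrow\quad2k\le n+N-1.
\end{equation}

Assume that $K(n,k)\ne0$; in particular $k\le n$. For $0\le i\le n$, let $\cN_i\subset\cE\otimes S^{n-i}$ be the span of the partial derivatives of order $i$ of the elements of $K(n,k)$. It is the image of $K(n,k)\otimes\Sym^iV^*$ under contraction, so it is a $Q$-submodule. Differentiation lowers the filtrations by at most one step, and hence
$$\cN_i\subset K(n-i,k-i)\qquad\mbox{for }i\le k.$$
Put $\cW_i=R\,\cN_i$, and let $r_i$ be its slope. Euler's identity gives $\cW_i\subset\cW_{i+1}$. The last term is $\cW_n=\cE'\otimes R$, where $\cE'=\cN_n\subset\cE$, and its slope is $e'=\rk\cE'$.

By the Leibniz rule, differentiation induces surjections
$$(\cW_{i+1}/\cW_i)_{m+1}\otimes V^*\longrightarrow(\cW_{i+2}/\cW_{i+1})_m.$$
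So $r_i=r_{i+1}$ implies $r_{i+1}=r_{i+2}$. That is, the slopes increase strictly until they reach $e'$. They are positive multiples of $e/N$, and $e'\le e$. Therefore $r_i=e'$ for some $i\le N-1$.

If $i\ge k$, then $2k\le n+i$ and we are done. If $i<k$, then $\rho_{m,k-i}$ kills $(\cW_i)_m$, and lemma \ref{hilb}(b) gives, for all large $m$,
$$\rk\rho_{m,k-i}(\cE'\otimes S^m)\le e'(m+1)-e'(m+1-n+i)=e'(n-i).$$
Take $J\supset\cE'$ as in lemma \ref{jets}. Semistability gives $\rk J\ge2e'$, so that
$$2e'(k-i)\le(k-i)\rk J\le e'(n-i).$$
Again $2k\le n+i$. This proves (\ref{shid}).

Now the graded submodule $\oplus_mK(m,k)$ is saturated, because multiplication embeds $S^m/\Fil_i^k$ in $(S^{m+1}/\Fil_i^k)\otimes V^*$. Let the $d_i$ be the integers attached to it by lemma \ref{hilb}(a). By semistability, the only induced submodule containing $\cE$ is $U$. So lemma \ref{jets} gives
$$\rk K(m,k)=e(m+1)-2ke$$
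for infinitely many $m$. It follows that there are $N$ integers $d_i$, with sum $2kN$. Since $K(d_i,k)\ne0$, (\ref{shid}) gives $d_i\ge2k-N+1$. Put $b_i=d_i-2k$. The cokernel in the statement has rank
$$2ke-e(n+1)+\frac eN\sum_i(n+1-d_i)_+=\frac eN\sum_i(d_i-n-1)_+,$$
as required. $\Box$

\section{Preliminaries on Galois cohomology}

Let $\fX$ be the maximal abelian pro-$p$ quotient of $\Gal(F_\Sigma/F_\infty)$. For $w|p$, let $\fX_w$ be the maximal abelian pro-$p$ quotient of the absolute Galois group of $F_{\infty,w}$, and let $D_w\subset G$ be the decomposition group. Choose representatives $L_1,\ldots,L_s$ for the $G$-orbits of the lines $L_w$. Above each $v|p$, choose one place $w$ such that $L_w$ is one of the $L_i$. Summing over these places, put
$$\fU_i=\bigoplus_{L_w=L_i}\La(B_i)\otimes_{\La(D_w)}\fX_w,\qquad\fU=\bigoplus_i\La\otimes_{\La(B_i)}\fU_i.$$
There is a natural map $\fU\to\fX$ of finitely generated $\La$-modules.

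We will repeatedly use Lazard's theorem \cite{lazard} that the cohomology of a closed subgroup of $G$, with coefficients in a finite-dimensional $\Q_p$-representation $W$, embeds in that of its Lie algebra. In particular, its dimension is bounded in terms of $\dim W$. Also, the decomposition groups of finite places in $G$ are infinite, so the fixed field of $G(m)$ has $O(p^{3m})$ finite places above $\Sigma$. The following lemma is standard (compare \cite{OV}).

\begin{lem}\label{ranks}
The cokernel of $\fU\to\fX$ is torsion. For every character $\zeta$ of $Z$,
$$\rk\fU_\zeta=d/|Z|,\qquad\rk\fX_\zeta=d/(2|Z|).$$
\end{lem}
{\em Proof.} Let $Y$ be the cokernel, and let $K$ be the fixed field of $G(m)$. By inflation and restriction, a subspace of bounded codimension in $\Hom_{G(m)}(Y,\Q_p)$ comes from classes in $H^1(F_\Sigma/K,\Q_p)$ whose localizations above $p$ lie in the groups $H^1(D_w\cap G(m),\Q_p)$. A class is determined by these localizations, since $K$ has finite class number. So the dimension is $O(p^{3m})$, and $Y$ is torsion by (\ref{growth}).

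Now let $K'$ be the fixed field of $ZG(m)=Z\times G(m)$. It is totally imaginary, of degree $d[G:G(m)]/|Z|$. Let $W$ be the twist of $\Q_p(2)$ by a character of $Z$, chosen so that $Z$ acts on $W$ by $\zeta$. Then $H^2(F_\Sigma/K',W)=0$ \cite{soule}. The Euler characteristic formulas give
$$\dim H^1(F_\Sigma/K',W)=\tfrac12[K':\Q],\qquad\sum_{v|p}\dim H^1(K'_v,W)=[K':\Q].$$
By inflation and restriction, these numbers differ by $O(p^{3m})$ from the dimensions of $\Hom_{G(m)}(\fX_\zeta,W)$ and $\Hom_{G(m)}(\fU_\zeta,W)$. Apply (\ref{growth}) to $\fX_\zeta(-2)$ and $\fU_\zeta(-2)$. $\Box$
\medskip

The arithmetic input is the following theorem of Newton and Thorne \cite{NT}, in the form given to it in \cite{thorne}.
\begin{quote}
Let $L$ be a CM field with maximal totally real subfield $L^+$. Let $r$ be the $p$-adic Galois representation attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $GL_n$ over $L$. If $r$ is irreducible over $L(\mu_{p^\infty})$, then $H^1_f(L^+,\ad r)=0$.
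\end{quote}
Here $\ad r$ is the Lie algebra of $GL_n$, with the action of the Galois group of $L^+$ defined by the conjugate self-duality. If $r$ is a Tate twist of the restriction of an orthogonal representation $r_0$ over $L^+$, then
$$\ad r=\wedge^2r_0\oplus(\Sym^2r_0\otimes\delta),$$
where $\delta$ is the quadratic character of $L/L^+$.

For a character $\chi$ and $W=W_m\otimes\chi$, write $W_w^+\subset W$ for the subspace of dimension $m$ given by $\Fil_w^{m+1}S^{2m}$. Define $W_i^+$ from $L_i$ in the same way.

\begin{lem}\label{adjoint}
Let $m\ge1$, and let $\chi$ be a character of $G$ of finite order that takes the value $(-1)^{m+1}$ on every complex conjugation. Put $W=W_m\otimes\chi$. Then the dimension of
$$\{f\in\Hom_G(\fX,W)\ |\ f(\fX_w)\subset W_w^+\mbox{ for all }w|p\}$$
is bounded independently of $m$ and $\chi$.
\end{lem}
{\em Proof.} We first show that $H^1_f(F,W)=0$. The representation $W_m$ is orthogonal, has distinct Hodge--Tate weights, and belongs to an irreducible compatible system. So it becomes automorphic over some totally real extension $F'/F$ (\cite{BLGGT}, theorem 5.4.1). Let $L$ be the compositum of $F'(\mu_p)$ and the field cut out by $\chi$. This is a CM field, abelian over $F'$, and $\chi$ restricts to $\delta^{m+1}$ over $L^+$. Since $W_m$ is irreducible over $L(\mu_{p^\infty})$, solvable base change \cite{AC} allows us to apply the theorem above to a Tate twist of it. Now $W_m$ is a summand of $\wedge^2W_m$ for odd $m$, and of $\Sym^2W_m$ for even $m$. Hence $H^1_f(L^+,W)=0$, and so $H^1_f(F,W)=0$.

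All the cohomology of $\mathfrak{sl}_2$ with coefficients in $W$ vanishes. Hence so does that of $G$, and
$$\Hom_G(\fX,W)=H^1(F_\Sigma/F,W).$$
It remains to see that at each finite $v\in\Sigma$, a bounded number of linear conditions forces the classes in the statement into $H^1_f(F_v,W)$.

For $v\nmid p$, the codimension of $H^1_f$ in $H^1$ is $\dim H^0(F_v,W^*(1))$. This is zero by weights if the reduction is potentially good. If it is potentially multiplicative, the inertia invariants have dimension at most one.

For $v|p$, let $\eta$ be the character of $D_w$ on $L_w\otimes(V/L_w)^{-1}$, which is cyclotomic on inertia. The constituents of $W_w^+$ are the $\chi\eta^i$ with $1\le i\le m$, and those of $W/W_w^+$ are the $\chi\eta^i$ with $-m\le i\le0$. The image of one of our classes in $H^1(F_v,W/W_w^+)$ lies in $H^1(D_w,W/W_w^+)$. The Lie algebra of $D_w$ is solvable, and its only possible non-zero root is the differential of $\eta$. So only the constituent $i=0$ contributes to this group, which has dimension at most $3$. After three conditions, the class comes from $H^1(F_v,W_w^+)$. Finally, the local Euler characteristic formula and the dimension formula of \cite{BK} show that $H^1_f(F_v,W_w^+)$ has codimension $\dim H^2(F_v,W_w^+)\le1$ in $H^1(F_v,W_w^+)$. $\Box$

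\section{Proofs}

Call a character $\zeta$ of $Z$ {\em good} if it extends to a character $\chi_0:G\to\mu_{p-1}$ that takes the same value on all complex conjugations. For any $\zeta$, put
$$U_i=Q(B_i)\otimes_{\La(B_i)}\fU_{i,\zeta},\qquad U=Q\otimes_\La\fU_\zeta=\bigoplus_i\Ind_{B_i}^GU_i.$$
By lemma \ref{ranks}, there is an exact sequence
\begin{equation}\label{seq}
0\to\cE\to U\to Q\otimes_\La\fX_\zeta\to0,
\end{equation}
in which $\cE$ has rank $e=d/(2|Z|)=N/[G:G^\circ]$ and $U$ has rank $2e$.

\begin{prop}\label{stable}
If $\zeta$ is good, then $\cE\subset U$ is semistable.
\end{prop}
{\em Proof.} Let $J=\oplus_i\Ind_{B_i}^GU_i'$ be an induced submodule, and put $\cY=U/(J+\cE)$. Since
$$\rk\cY=e-\rk J+\rk(\cE\cap J),$$
the inequality to be proved is equivalent to
\begin{equation}\label{goal}
2\rk\cY\le\rk(U/J).
\end{equation}
By lemma \ref{borel}, the image of $\fU_i$ in $U_i/U_i'$ is contained in a lattice $P_i$ that is a direct sum of modules $\La(B_i)e_\theta$, with $\theta|Z=\zeta$. Both $\fX$ and the $P_i$ map to $\cY$. Let $Y\subset\cY$ be the $\La$-module generated by their images. The cokernel $Y'$ of $\fX\to Y$ is torsion, and each map $\fU_i\to\fX\to Y$ factors through $P_i$.

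Apply lemma \ref{approx} to $Y$ and $Y'$. Choose the parity of $m$ so that $\chi_0$ is $(-1)^{m+1}$ on complex conjugations; the same is then true of $\chi=\chi_0\psi$, as $\psi$ has odd order. With $W=W_m\otimes\chi$, we have along an infinite set of $m$
$$\dim\Hom_G(Y,W)=2m|Z|\rk\cY+O(1),\qquad\dim\Hom_G(Y',W)=O(1).$$
Write $B_i=B_i^\circ\rtimes\Delta_i$. The characters of $\Delta_i$ on $W/W_i^+$ are $\chi$ times $m+1$ consecutive powers of a faithful character of $\Delta_i/Z$. So each $\theta$ extending $\zeta$ occurs $m|Z|/|\Delta_i|+O(1)$ times. By lemma \ref{borel},
$$\sum_i\dim\Hom_{B_i}(P_i,W/W_i^+)=m|Z|\rk(U/J)+O(1).$$
Therefore the $f\in\Hom_G(Y,W)$ that take every $P_i$ into $W_i^+$ form a space of dimension at least
$$m|Z|\big(2\rk\cY-\rk(U/J)\big)-O(1).$$
Pulling back to $\fX$ maps this space to the space of lemma \ref{adjoint}, with kernel contained in $\Hom_G(Y',W)$. Its dimension is thus bounded as $m\to\infty$, and (\ref{goal}) follows. $\Box$\medskip

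{\em Proof of theorem 0.1.} The Galois action on $A_n$ is trivial over $F_\infty$, so
$$\Sel_{n,k}=\{f\in\Hom(\fX,A_n)\ |\ f(\fX_w)\subset\Fil_w^k\mbox{ for all }w|p\}.$$
Put $l=n+1-k$. Under the perfect pairing $S^n\times S^n\to(\det V)^n$, the annihilator of $\Fil_w^k$ is $\Fil_w^l$. Hence $Q\otimes_\La X_{n,k}$ is the twist by $(\det V)^{-n}$ of a direct sum over $\zeta$ of modules
$$X(\zeta)=\coker\Big[\bigoplus_i\Ind_{B_i}^G(U_i\otimes\Fil_i^lS^n)\longrightarrow(Q\otimes_\La\fX_\zeta)\otimes S^n\Big].$$
By (\ref{seq}), $X(\zeta)$ is also the cokernel of $\rho_{n,l}$ on $\cE\otimes S^n$.

Suppose that $\zeta$ is good, and put $x=2l-n-1=n+1-2k$. Propositions \ref{stable} and \ref{zero} give
$$\rk X(\zeta)=\frac eN\sum_{i=1}^N(x+b_i)_+,\qquad b_i\ge1-N,\quad\sum b_i=0.$$
The conditions on the $b_i$ imply that $|b_i|\le(N-1)^2$. So the rank equals $ex_+$ when $|x|\ge(N-1)^2$. For arbitrary $x$, the excess over $ex_+$ is non-negative by convexity. It is largest at $x=0$, where it equals
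$$\frac eN\sum_i(-b_i)_+\le e(N-1).$$

The characters of $Z$ that are trivial on $Z\cap\{\pm1\}$ are those of the form $z\mapsto z^{2a}$, and there are $\epsilon|Z|$ of them. They are good, since they extend to powers of the Teichm\"uller lift of the determinant. The corresponding $X(\zeta)$ make up the summand $X'_{n,k}$. As $e|Z|=d/2$, summing over them gives the first two statements.

If $F=\Q$ and $E$ has a rational $p$-isogeny, the character of $G$ on its kernel lifts to a character $G\to\mu_{p-1}$ that is the identity on $Z$. Its powers extend all the characters of $Z$, and there is only one class of complex conjugations. So every $\zeta$ is good, and we can sum over all of them. $\Box$
\medskip

{\em Proof of corollary 0.2.} Put $k=1-r$ and $W=S^n(r)$, and let $W_w^+=(\Fil_w^kS^n)(r)$. This is the part of $W$ on whose constituents inertia acts by positive powers of the cyclotomic character. The group $\Gamma_m=\Gal(F_\infty/K_m)$ is generated by $G(m)$ and $G\cap\{\pm1\}$. Since $n$ is even, the space
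$${\cal S}_m=\{f\in\Hom_{\Gamma_m}(\fX,W)\ |\ f(\fX_w)\subset W_w^+\mbox{ for all }w|p\}$$
is $\Hom_{G(m)}(X'_{n,k},\Q_p(r))$. We have $[K_m:\Q]=\epsilon d[G:G(m)]$, which has the order of $p^{4m}$. So theorem 0.1 and (\ref{growth}) give the stated formula for $\dim{\cal S}_m$.

The restriction map $H^1(F_\Sigma/K_m,W)\to\Hom_{\Gamma_m}(\fX,W)$ has kernel and cokernel of bounded dimension. It remains to compare local conditions at the $O(p^{3m})$ finite places $v$ of $K_m$ above $\Sigma$. For $v\nmid p$, the whole of $H^1(K_{m,v},W)$ has bounded dimension. For $v|p$, consider the two subspaces
$$H^1_f(K_{m,v},W)\qquad\mbox{and}\qquad\ker\big[H^1(K_{m,v},W)\to\Hom(\fX_w,W/W_w^+)\big].$$
Both contain the image of $H^1_f(K_{m,v},W_w^+)$. By the local Euler characteristic formula, the dimension formula of \cite{BK} and Lazard's theorem, all three spaces have dimension
$$[K_{m,v}:\Q_p]\dim W_w^+ +O(1).$$
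Hence $\dim H^1_f(K_m,W)=\dim{\cal S}_m+O(p^{3m})$. $\Box$
\medskip

{\em Proof of corollary 0.3.} In both cases $G$ is triangular modulo $p$. Let $G^\circ$ be its Sylow pro-$p$ subgroup. Then $G/ZG^\circ$ embeds in $\F_p^*$ by the ratio of the diagonal entries. For $p=5$, the group $GL_2(\Z_5)$ has no element of order $5$, so $G^\circ$ is torsion-free and $N\le2$. The last statement of theorem 0.1 gives (ii).

For $p=3$, an element of order $3$ has characteristic polynomial $t^2+t+1$, which has no root modulo $9$. It cannot preserve a cyclic subgroup of order $9$. So under the hypothesis of (i), $G^\circ$ is torsion-free and $N=1$, and $(R_{n,k})$ holds without exception. The classical Selmer group is contained in $\Sel_{1,1}$, which is cotorsion by $(R_{1,1})$. $\Box$
\medskip

{\bf Remark:} Automorphic forms enter only through proposition \ref{stable}. A proof of semistability for the characters with $\zeta(-1)=-1$ would extend theorem 0.1 to all of $X_{n,k}$.

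\end{document}
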